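# Every finite graph has a Ramanujan $n$-lift for all large $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite connected graph whose universal cover has spectral radius $\rho$. We prove that, with probability bounded away from zero, all new eigenvalues of a random $n$-lift of $G$ lie in $[-\rho,\rho]$. The graph need not be regular or bipartite. We also prove that the excess over $\rho$ is $O(n^{-2/3})$ in probability, and that a Ramanujan lift can be found in deterministic polynomial time.

## 1. Introduction

Let $G$ be a finite connected graph, with loops and multiple edges allowed. An *$n$-lift* replaces each vertex by a fibre of $n$ vertices and each edge by a perfect matching between fibres. Its *new* eigenvalues are the adjacency eigenvalues on functions that sum to zero on every fibre. Let $\lambda_{\rm new}$ be their largest absolute value, and let $\rho$ be the spectral radius of the universal cover. The lift is *Ramanujan* if $\lambda_{\rm new}\le\rho$.

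Whether every graph has a Ramanujan lift with $n\ge2$ has been open. The best previous results are these.

- Marcus, Spielman and Srivastava [MSS] for $n=2$, and Hall, Puder and Sawin [HPS] for all $n$, found lifts of loopless graphs whose new eigenvalues are bounded *above* by $\rho$. This settles the bipartite case.
- Bilu and Linial [BL] conjectured that every regular graph has a Ramanujan 2-lift. Xu [Xu] disproved this, and Beiruty [Be] did so in every degree. Xu asks whether every regular graph has a Ramanujan $n$-lift for some $n\ge2$.
- For random lifts, Bordenave and Collins [BC] proved $\lambda_{\rm new}\le\rho+o(1)$, and [CGTV] gives the rate $n^{-1/8+o(1)}$. Huang and Xu [HX] proved a local law.
- Huang, McKenzie and Yau [HMY] proved Tracy–Widom fluctuations on the scale $n^{-2/3}$ for uniformly random regular graphs, so about 69% of them are Ramanujan. This does not cover lifts of a prescribed graph.
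- Polynomial-time constructions include the arithmetic ones [LPS], bipartite ones [Co], and ones that lose an additive $\epsilon$ [MOP, OW].

Put $k=|E(G)|-|V(G)|+1$. If $k\le1$, then $\rho$ equals the spectral radius of $G$ and every lift is Ramanujan. Let $G_n$ be a uniformly random $n$-lift.

**Theorem 1.** *Let $k\ge2$, and put $\pi(K)=\liminf_n\mathbb P\big(\lambda_{\rm new}(G_n)<\rho+Kn^{-2/3}\big)$.*

*(a) $\pi(K)>0$ for every real $K$. In particular, $G$ has a Ramanujan $n$-lift for all large $n$.*

*(b) $\pi(K)\to1$ as $K\to\infty$.*

*(c) For fixed $G$ and $K$, a deterministic polynomial-time algorithm finds, for every large $n$, an $n$-lift with $\lambda_{\rm new}<\rho+Kn^{-2/3}$.*

This answers Xu's question. Taking $G=K_{d+1}$ in (c) constructs simple non-bipartite Ramanujan graphs of every degree $d\ge3$. The method also handles the inner spectral edge of a biregular tree.

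**Theorem 2.** *Let $G$ be connected, bipartite and $(a+1,b+1)$-biregular, with $2\le a<b$. Suppose it has a cycle of length $2 \bmod 4$, as $K_{a+1,b+1}$ does. For large $n$, with probability bounded away from zero, every new singular value of the biadjacency matrix of $G_n$ lies in $(\sqrt b-\sqrt a,\sqrt b+\sqrt a)$.*

We do not identify the limiting distribution of $\lambda_{\rm new}$.

**Method.** Part of our argument resembles the principle of Liu and Zou [LZ]. The spectral edge is governed by the Markov chain of squared entries, run for about $n^{1/3}$ steps, and can be controlled by comparing that chain with a reference chain. Their diagram estimates need small entries, which fails at bounded degree. We instead reveal the lift gradually and make a loosely analogous comparison for the Schur complement on the unmatched half-edges. A change of measure of bounded cost then pushes both spectral edges inward.

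Tracking resolvents and their loops by martingales follows [SW, YY]. Attaching tree branches to missing edges follows [HMY, HX]. The greedy potential argument is in the spirit of [BSS], and Lemma 4 is a form of a classical fact [NW]. The proofs below do not rely on these papers.

## 2. Reduction to a matrix theorem

Let $\mathcal E$ be a set of $2k\ge4$ *types*, with a fixed-point-free involution $e\mapsto\bar e$ whose permutation matrix is $\sigma$. Take $n$ *stubs* of each type. Independently for each pair $\{e,\bar e\}$, match the stubs of type $e$ uniformly to those of type $\bar e$. Let $\Pi$ be the resulting symmetric involution on functions that sum to zero on every type. We write $B$ for $B\otimes I$.

A symmetric matrix is *balanced* if it is invertible and has signature zero. For example, $\Pi$ is balanced.

Call a real symmetric $\mathcal E\times\mathcal E$ matrix $B$ *critical* if its zero entries are exactly its diagonal entries, and some positive unit vector $h$ satisfies
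$$(B\circ B)h=h=\sigma h,\qquad \kappa:=\operatorname{Tr}(B\operatorname{diag}h)^3\ne0 .$$
Here $\circ$ is the entrywise product. By Perron–Frobenius, $\|B\circ B\|=1$, all $|B_{ef}|<1$, and $1$ is a simple eigenvalue of both $B\circ B$ and $(B\circ B)\sigma$. Conjugating the latter by $\operatorname{diag}h$ gives a stochastic matrix, the variance-profile chain.

**Theorem 3.** *Let $(B^\alpha)$ be a finite family of critical matrices, indexed by "colours", such that $1$ is not an eigenvalue of $(B^\alpha\circ B^\beta)\sigma$ for $\alpha\ne\beta$. Let $B_n^\alpha=B^\alpha+n^{-2/3}\dot B^\alpha+O(1/n)$ be symmetric. Let $\pi$ be the liminf of the probability that every $\Pi-B^\alpha_n$ is balanced.*

*(a) $\pi>0$.*

*(b) If $\lambda\ge1$ and $\sum_eh^\alpha_e\dot B^\alpha_{ee}=-\lambda^2/\kappa^\alpha$ for all $\alpha$, then $\pi\ge1-C/\lambda$, where $C$ depends only on $(B^\alpha)$.*

*(c) If all these matrices have algebraic entries of bounded degree, computable in polynomial time, then for large $n$ a suitable $\Pi$ can be found in deterministic polynomial time.*

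### Linearisation

For a directed edge $e$ of $G$, let $o(e)$ and $t(e)$ be its origin and terminus. Write $e\to f$ if $t(e)=o(f)$ and $f\ne\bar e$. A *solution at $z_0$* is a real vector $g$ with
$$1/g_e=z_0-\sum_{f:\,e\to f}g_f,\qquad d_e^2:=1-g_eg_{\bar e}>0\quad\text{for all }e. \tag{1}$$
Take $d_e>0$. Put $\gamma_u^{-1}=z_0-\sum_{o(f)=u}g_f$, so that $\gamma_{t(e)}=g_e/d_e^2$.

Fix a spanning tree with adjacency matrix $H$, and let $\mathcal E$ consist of the directed edges outside it. After relabelling fibres, the adjacency matrix of $G_n$ on the new space is $A=H+S\Pi S^T$, where $S_{ue}=\mathbf 1_{u=o(e)}$. Regard $g$, $d$ and $\bar g=(g_{\bar e})$ as diagonal matrices on $\mathcal E$. For $z$ near $z_0$, put
$$\Gamma_z=(z-H-SgS^T)^{-1},\qquad B_z=dS^T\Gamma_zSd-\bar g .$$

Eliminate the vertices of the tree from the leaves to the root. At $z_0$ the pivots are the numbers $1/g_e$, for $e$ pointing away from the root, and $1/\gamma_{\rm root}$. Thus $\Gamma_z$ exists and has the inertia of $\operatorname{diag}\gamma$. By (1), $\Gamma_{z_0}(u,u')$ is $\gamma_u$ times the product of $g$ along the tree path from $u$ to $u'$.

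We have $(\Pi-g)^{-1}=d^{-1}(\Pi+\bar g)d^{-1}$. The matrix $\Pi-g$ is balanced, since $\Pi-tg$ is invertible for $0\le t\le1$. The two Schur complements of
$$\begin{pmatrix}\Gamma_z^{-1}&S\\S^T&(\Pi-g)^{-1}\end{pmatrix}$$
are $z-A$ and $d^{-1}(\Pi-B_z)d^{-1}$. Therefore
$$\Pi-B_z\text{ is balanced}\iff z-A\text{ has the inertia of }\operatorname{diag}\gamma\otimes I_{n-1}. \tag{2}$$

For edge weights $c$, define a matrix $J[c]$ on $\mathcal E$ as follows. Put $J[c]_{e\bar e}=0$. For $f\ne\bar e$, let $J[c]_{ef}$ be $c_e$ times the product of $c$ along the tree path from $t(e)$ to $o(f)$. Then $B=B_{z_0}$ satisfies $\sigma B=d^{-1}J[g]d$. In particular, its zero entries are exactly its diagonal entries.

Suppose the irreducible matrix $J[g^2]$ has spectral radius $1$. Then $(B\circ B)h=\sigma h$ for some $h>0$. Multiply $B_z$ on both sides by $\operatorname{diag}((h_e/h_{\bar e})^{1/4})$. This congruence fixes $\Pi$, replaces $h_e$ by $\sqrt{h_eh_{\bar e}}$, and preserves $\kappa$. So we may assume that $B$ is critical, provided $\kappa\neq0$.

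Now let $g,g'$ be two such solutions with $|g|=|g'|$. Then $\sigma(B\circ B')$ is similar to $J[gg']$. If $J[gg']\psi=\psi\ne0$, Perron–Frobenius forces equality in $|\psi|\le J[g^2]|\psi|$. The signs of the entries of $J[gg']$ are then $\operatorname{sgn}(\psi_e\psi_f)$. Hence the eigenvalue hypothesis of Theorem 3 holds if
$$\textstyle\prod g_eg'_e<0\quad\text{along some cycle of }G. \tag{3}$$

**Lemma 4.** *There is a positive solution at $\rho$ for which $J[g^2]$ has spectral radius $1$. It can be chosen algebraic, and $\rho$ is algebraic.*

*Proof.* A positive solution at $z$ forces $z\ge\rho$. Indeed, orient the universal cover away from a root and sum
$$2F(o(e))F(t(e))\le g_eF(o(e))^2+F(t(e))^2/g_e$$
over its edges. By (1), the adjacency form is at most $z\|F\|^2$.

For $z>\rho$, let $g_e(z)$ be the resolvent entry at the root of the branch entered through $e$. By Schur complements this is a positive solution, and the resolvent of the cover has entries $\gamma_u\prod g$. Since $\gamma>0$, we have $1/z\le g_e\le z$. Square summability of the resolvent shows that $J[g^2]$ has spectral radius below $1$.

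Let $z\downarrow\rho$ along a convergent subsequence. The limit satisfies the equations in (1), with $g_eg_{\bar e}\le1$ and with spectral radius at most $1$.

Suppose $g_eg_{\bar e}=1$ for some edge. Then $\gamma^{-1}=0$ at its endpoints, and by connectivity equality holds on all edges. Thus $J[g^2]_{ee}J[g^2]_{\bar e\bar e}=1$ for $e\in\mathcal E$. Irreducibility then makes the spectral radius exceed $1$, a contradiction.

The Jacobian of the recursion is $I-(g_e^2\mathbf 1_{e\to f})$. Its determinant is $\det(I-J[g^2])$, because the block of $(g_e^2\mathbf 1_{e\to f})$ on tree edges is nilpotent. If the spectral radius were below $1$, the implicit function theorem would give a positive solution at some $z<\rho$. So it equals $1$.

Finally, $\rho$ is the least $z$ with a positive solution. The required pairs $(\rho,g)$ therefore form a nonempty semialgebraic set over $\mathbb Q$, which has an algebraic point. ∎

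*Proof of Theorem 1.* Take $g$ from Lemma 4, for which $\kappa>0$, and take $z=\rho+Kn^{-2/3}$. If $G$ is bipartite, this one colour suffices by symmetry of the spectrum. Otherwise add the solution $-g$ at $-\rho$, evaluated at $-z$. An odd cycle gives (3). Parts (a) and (c) follow from (2) and Theorem 3, taking $K$ rational in (c).

Since $\partial_z\Gamma_z=-\Gamma_z^2$, we have $\sum h_e\dot B_{ee}=-cK$ with $c>0$. The matrix for the second colour is $-DB_zD$, where $D$ is a diagonal sign matrix coming from a 2-colouring of the tree. So Theorem 3(b) applies to both colours with $\lambda=\sqrt{c\kappa K}$. ∎

*Proof of Theorem 2.* Put $g_e=b^{-1/2}$ on edges entering a vertex of degree $a+1$, and $g_e=\pm a^{-1/2}$ on the others. These are solutions at $\sqrt b\pm\sqrt a$, and (3) holds. Let $\psi_e=a$ and $\psi_e=b$ on the two classes respectively. Then $\psi_e=g_e^2\sum_{e\to f}\psi_f$, so $J[g^2]$ has spectral radius $1$.

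Before normalisation, $h=\psi/d^2$. Group the triples in $\kappa$ by the median $u$ of their origins in the spanning tree. This gives
$$\kappa=\sum_u\gamma_u^3\sum_{e,f,f'\text{ distinct, leaving }u}\psi_e\psi_f\psi_{f'} .$$
This is a positive multiple of $(a-1)/\sqrt a\pm(b-1)/\sqrt b\ne0$.

Apply Theorem 3(a) and (2). At $\sqrt b+\sqrt a$, all $\gamma_u$ are positive. At $\sqrt b-\sqrt a$, they are negative exactly on the smaller side of $G$. So the number of new eigenvalues above that point equals the number of new singular values. ∎

## 3. The reference chain and the exposure process

It remains to prove Theorem 3. Fix rationals with $\max|B^\alpha_{ef}|<\theta<\theta_1<\theta_2<1$. We choose $\lambda\ge1$, then $\Lambda\ge1$, then a large even integer $p$, and finally let $n\to\infty$. Put
$$N=n-1,\quad \ell=N^{1/3},\quad\delta=\lambda/\ell,\quad W=N^{2/p}.$$

**Conventions.** Constants $C$ depend only on $(B^\alpha)$ and the $\theta$'s. Constants $C'$ and $O(\cdot)$ may depend on all fixed parameters. We write $x\lesssim y$ if $x\le C'W^{c}y$ with $c$ absolute, hence independent of $p$. We omit colour superscripts when only one colour is involved. The norms $\|\cdot\|_2,\|\cdot\|_4$ are Schatten norms, and $|\cdot|$ is Euclidean.

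### 3.1 Making the chain subcritical

Let $\Omega=(\delta/\kappa)\operatorname{diag}h$ and $\Omega_1=(1-\Omega^2)^{1/2}$. Define
$$\tilde B=\Omega+\Omega_1B_n(1+\Omega B_n)^{-1}\Omega_1.$$
The same map fixes $\Pi$, because $\Pi^2=1$ and $\Omega$ commutes with $\Pi$. Hence
$$\Pi-\tilde B=\Omega_1(1+\Pi\Omega)^{-1}(\Pi-B_n)(1+\Omega B_n)^{-1}\Omega_1 .$$
Scaling $\Omega$ to zero gives a path of symmetric matrices of constant rank. So it suffices to make $\Pi-\tilde B$ balanced.

We have $\tilde B=B+\Omega-B\Omega B+O(\delta^2)$. The first-order term has zero diagonal, and
$$\tilde B_{ee}=(B\Omega B\Omega B)_{ee}+n^{-2/3}\dot B_{ee}+O(1/n).$$
Thus $v=\ell^2(\tilde B_{ee})_e$ is bounded, and
$$h\cdot v=\nu+O(1/\ell),\qquad \nu:=\lambda^2/\kappa+\textstyle\sum_eh_e\dot B_{ee}. \tag{4}$$

Put $T^{\alpha\beta}=\tilde B^\alpha\circ\tilde B^\beta$. By first-order perturbation theory, the Perron eigenvalues of $T^{\alpha\alpha}$ and $T^{\alpha\alpha}\sigma$ are $1-2\delta+O(\delta^2)$. By Cauchy–Schwarz, $\|T^{\alpha\beta}\|\le1/(1+\delta)$ for all $\alpha,\beta$.

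Time $m$ runs down from $N$ to $m_0=\lceil N^{2/5}\rceil$. Put
$$\tau=m/N,\quad M=m+\lambda\ell^2,\quad L=M/\ell^2,\quad\varepsilon=\ell/M,\quad\chi=1/(m\varepsilon).$$
Then
$$\varepsilon^2L=1/M,\quad \sum_m\varepsilon^2\le1/\lambda,\quad L/m\le\chi^2,\quad L\chi^2=O(N^{-2/15}). \tag{5}$$
A quantity is *negligible* if it is $O(N^{-c}/m)$ for some $c>0$. Negligible errors sum to $o(1)$. For large $p$, anything $\lesssim N^{-1/20}/m$ is negligible.

For each pair of colours, define the Green functions
$$U_m=\tfrac MN\big(1-(1-\tau)T\sigma\big)^{-1},\qquad\Theta_m=T\big(1-(1-\tau)\sigma T\big)^{-1}.$$
They satisfy $\|U_m\|\le2$, $\|\Theta_m\|\le N/M$, and $\Theta_{m-1}-\Theta_m=\Theta_{m-1}\sigma\Theta_m/N$. Consequently
$$\mathsf A:=U_{m-1}U_m^{-1}=(1-\tfrac1M)(1+\tfrac1N\Theta_{m-1}\sigma)=1-\tfrac1M+\tfrac1N\Theta_m\sigma+O(M^{-2}),\qquad\|\mathsf A\|\le1. \tag{6}$$
For $m=O(\ell^2)$, put $u_m=M/(M+\lambda\ell^2)\in[\frac12,1]$. Simplicity of the Perron eigenvalue and the hypothesis on distinct colours give
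$$U_m^{\alpha\alpha}=u_mhh^T+O(1/\ell),\qquad U_m^{\alpha\beta}=O(1/\ell)\quad(\alpha\ne\beta). \tag{7}$$

### 3.2 Exposure

At time $m$, each type has $m+1$ free stubs. Let $P_e$ be the orthogonal projection onto zero-sum functions on the free stubs of type $e$. Choose independent uniform free stubs $a_e$, one of each type, and match $a_e$ to $a_{\bar e}$. Iterating produces a uniform $\Pi$. Primes on evolving quantities refer to time $m-1$.

The unit vectors $\xi_e=\sqrt{1+1/m}\,P_e\mathbf 1_{a_e}$ are independent, and
$$\mathbb E\xi_e=0,\qquad\mathbb E\xi_e\xi_e^T=P_e/m,\qquad P_e'=P_e-\xi_e\xi_e^T. \tag{8}$$
Every completion of the matching maps $\xi_e$ to $\xi_{\bar e}$.

For each colour we maintain a symmetric matrix $R$ on the range of $P=\sum P_e$, starting from $\tilde B\otimes I$. We extend $R$ by zero and view it as a matrix indexed by free stubs. Let $\Xi$ have columns $\xi_e$, and set
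$$Y=R\Xi,\quad Q=\Xi^TR\Xi,\quad F=(\sigma-Q)^{-1},\quad \hat R=R+YFY^T,\quad R'=P'\hat RP'. \tag{9}$$
Then $\Pi'-R'$ is the Schur complement of the block $\sigma-Q$ in $\Pi-R$. So $\Pi-R$ is balanced if $\sigma-Q$ and $\Pi'-R'$ are.

### 3.3 Regular states

Put $X=\chi R$. A *loop* of length $j$ is an entry of the array
$$\mathcal X_j=\big(\operatorname{Tr}X^{\alpha_1}P_{e_1}X^{\alpha_2}P_{e_2}\cdots X^{\alpha_j}P_{e_j}\big)_{\vec\alpha,\vec e}.$$
Tensor powers such as $U^{\otimes j}$ act on the index $e_i$ by $U^{\alpha_i\alpha_{i+1}}$, cyclically. The array $\mathcal X_2$ contains the current variance profile, summed over types.

Let $m_1=\lceil\Lambda\ell^2\rceil$, and call $m_1<m\le2m_1$ the *window*. Let $\varphi_m$ equal $1$ for $m\ge2m_1$, equal $0$ for $m\le m_1$, and be linear in between. Our reference values are
$$\mathcal X_1^*=\varphi_mU_mv,\quad\mathcal X_2^*=\frac{\Theta_m}{N\varepsilon^2},\quad\mathcal X_3^*=U_m^{\otimes3}\big(\tilde B^{\alpha_1}_{e_3e_1}\tilde B^{\alpha_2}_{e_1e_2}\tilde B^{\alpha_3}_{e_2e_3}\big),\quad\mathcal X_4^*=0.$$
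Put $\eta=(\mathcal X_j-\mathcal X_j^*)_{j\le4}$. Initially its first three components vanish and $|\eta|=O(1/\ell)$.

Let $\tilde h$ be the unit Perron vector of $\sigma T^{\alpha\alpha}$, which tends to $h$. Put $\mathsf h=\sum\tilde h_eP_e$. For a free stub $x$, put $R_x=R\mathbf 1_x$ and $w_x=R_x^T\mathsf hR_x\asymp|R_x|^2$. Define
$$\mathsf S=\frac1{m+1}\sum_{x,x'}R_{xx'}^{2p},\qquad\mathsf D=\sum_xR_{xx}^2,\qquad\mathsf V=1+\frac1{m+1}\sum_xw_x^p .$$
A state is *regular* if $|\eta|\le1$ and, for every colour,
$$\mathsf S\le\theta_1^{2p}\tau^{1/4},\qquad\mathsf D\le\log^3N,\qquad\mathsf V\le\log N. \tag{10}$$

Until Section 6, expectations are over one step from a regular state. In such a state $\|X\|_4^4\le C|\eta|$. So loops of any bounded length $j\geq4$ are at most $C|\eta|$ in absolute value. Moreover,
$$|\mathcal X_3|\le C,\quad|\mathcal X_2|\le CL,\quad\|R\|\le Cm\varepsilon,\quad\|R\|_2^2\le Cm^2/M,\quad w_x\le W. \tag{11}$$

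### 3.4 Good steps

Let $Y_e$ be a column of $Y$, and let $y=y_x$ be its row at $x$. Thus $y_e=\sqrt{1+1/m}\,R_{xa_e}$ and $Q_{ef}=(1+1/m)R_{a_ea_f}$. Split $Q=Q^d+Q^o$ into its diagonal and off-diagonal parts. Put
$$\Sigma=\sum_{\{e,f\}\ne\{e',f'\}}|Q_{ef}Q_{e'f'}|,\qquad Z_0=\sum_{e\ne f}\sum_xY_{xe}^2Y_{xf}^2,$$
$$Z=Z_0+\sum_{e,f}(1+|Y_{\bar e}|^2)\,Q_{ef}^2\,(1+|Y_{\bar f}|^2).$$

We have $\|Y\|,\|Q\|\le C\sqrt W$. Averaging $y_e^2$ or $Q_{ef}^2$ over $a_e$ alone gives $\lesssim1/m$, where the case $e=f$ uses $\mathsf D$. Averaging in succession therefore gives
$$\mathbb E|y|^2,\ \mathbb E\|Q\|^2\lesssim m^{-1},\qquad\mathbb E\Sigma^2,\ \mathbb E|Q\sigma y|^2\lesssim m^{-2}. \tag{12}$$

A step is *good* if, for every colour,
$$\text{(G1)}\ \max_{e\ne f}|Q_{ef}|\le\theta_2,\qquad\text{(G2)}\ \Sigma\le m^{-1/4},\qquad\text{(G3)}\ Z\le\lceil\log_2N\rceil^6 .$$

Under (G1) and (G2), at most one entry of $Q$, up to symmetry, exceeds $m^{-1/8}$ in size. Let $Q_1$ retain only that entry and its transpose. If it is off-diagonal, then $\|Q_1\|\le\theta_2$. If it is diagonal, then $(\sigma Q_1)^2=0$. In both cases $\|(\sigma-tQ)^{-1}\|\le C(1+\|Q^d\|)$ for $0\le t\le1$. In particular, $\sigma-Q$ is balanced.

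The process will stop at a bad step. We may therefore *redefine* $F=\sigma+\sigma Q\sigma$ in (9) when (G1) or (G2) fails. Then, always,
$$F=\sigma+\sigma Q\sigma+\sigma QF^\sharp Q\sigma,\quad F^\sharp\in\{0,F\},\quad\|F\|\lesssim1, \tag{13}$$
$$E:=F-\sigma-\sigma Q^d\sigma\quad\text{satisfies}\quad\|E\|\le C(\|Q^o\|+\sqrt W\,\Sigma). \tag{14}$$
For (14) in the unmodified case, write $F-\sigma-\sigma Q\sigma=\sigma Q\sigma QF$. Then use $\|Q\sigma Q\|\le C(\Sigma+\|Q^o\|^2)$ and $\|Q^o\|\|Q^d\|\le C\Sigma$.

## 4. Comparison with the reference chain

Let $\mathsf A\eta=(\mathsf A^{\otimes j}\eta_j)_j$, and put $f_m=((\varphi_m-\varphi_{m-1})U_{m-1}v,0,0,0)$.

**Lemma 5.** *We have*
$$|\mathbb E\eta'-\mathsf A\eta-f_m|\le C(1+\varphi_m|v|)\varepsilon^2+\text{negligible}.$$
*Also $\eta'-\eta=\mathcal M+\mathcal R$, where $\mathbb E|\mathcal M|^2\le C\varepsilon^2$ and $\mathbb E|\mathcal R|^2$ is negligible.*

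*Proof.* By (9), a new loop equals
$$\Big(\frac{1-1/M}{1-1/m}\Big)^j\operatorname{Tr}\prod_i\big(X+\chi^{-1}X\Xi F\Xi^TX\big)^{\alpha_i}\big(P_{e_i}-\xi_{e_i}\xi_{e_i}^T\big),$$
where the superscript indicates the colour. Expand the trace using (13).

Call $c=\chi^{-1}\xi_e^TXP\cdots PX\xi_f$ a *segment*, where the factors have arbitrary colours and types. It is *long* if it has at least two factors $X$. Otherwise it is an entry of $Q$. It is *light* if it is not long or if $e\ne f$. By (8), (11) and (12):

- every segment has $|c|\lesssim1$ and $\mathbb Ec^2\lesssim L/m$;
- a long segment has $|c|\lesssim\chi$;
- a light segment has $\mathbb Ec^2\lesssim1/m$, and a long light one has $\mathbb Ec^2\le C\varepsilon^2$.

For long segments we used $|c|\le C\chi^{-1}|X\xi_e||X\xi_f|$, together with $|X\xi_e|\lesssim\chi$ and $\mathbb E|X\xi_e|^2\le CL/m$.

A term has *class $(r,s)$* if it contains $r$ entries of $\sigma$ or $F^\sharp$, and $s$ factors $-\xi_{e_i}\xi_{e_i}^T$. If $r+s>0$, it equals $\chi^s$ times a product of $r+s$ segments, with a coefficient $\lesssim1$. If $s=0<r$, at least one segment is long.

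We claim that all classes except $(0,0),(0,1),(1,0),(2,0)$ have negligible mean. Bound two segments by Cauchy–Schwarz and the others in supremum norm.

- If $s\ge2$, this gives $\lesssim\chi^2L/m$.
- Suppose a light segment is present, and either $s=1\le r$, or $s=0$ and $r\ge3$. One factor $\chi$ remains, from $s$ or from a third, long segment. This gives $\lesssim\chi\sqrt L/m$.
- Suppose no segment is light. Then $F^\sharp$ does not occur. Around the trace, each $\sigma$ reverses the type and everything else preserves it, so $r$ is even. Two factors $\chi$ remain, giving $\lesssim\chi^2L/m$.

The claim follows from (5).

Let $\mathcal M$ be the sum of the terms of class $(1,0)$. These are long light segments of mean zero. Every other class except $(0,0)$ has a segment and a spare factor $\chi$, and so has second moment $\lesssim\chi^2L/m$. The prefactor and the reference values contribute $O(L/m)$ to $\mathcal R$. This proves the second assertion.

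Classes $(0,0)$ and $(0,1)$, with the prefactor, have mean $(1-j/M)\mathcal X_j+O(L/m^2)$. A term of class $(2,0)$, summed over types, has mean
$$\chi^{-2}\sum_{e,f}\mathbb E(\xi_{\bar e}^TA_1\xi_f)(\xi_{\bar f}^TA_2\xi_e)=\varepsilon^2\sum_e\big[\operatorname{Tr}(A_1P_{\bar e})\operatorname{Tr}(A_2P_e)+\operatorname{Tr}(P_{\bar e}A_1P_eA_2^T)\big].$$
Here $A_1$ and $A_2$ contain $j+2$ factors $X$ in total. The prefactor changes this negligibly. Terms without a loop of length two are at most $C(1+|\mathcal X_1|)\varepsilon^2$.

For $j=1,3,4$, the remaining terms apply $\varepsilon^2\mathcal X_2\sigma=\Theta_m\sigma/N+\varepsilon^2\eta_2\sigma$ once to each index of $\mathcal X_j$. By (6), this gives the assertion for these $j$.

For $j=2$, the main terms are $(1-2/M)\mathcal X_2+\varepsilon^2\mathcal X_2\sigma\mathcal X_2$. The array $\mathcal X_2^*$ obeys the same recursion up to $O(L/M^2)$. Subtract the two recursions and use (6). ∎

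We now cancel $f_m$ by a change of measure. Fix a type $f$. In the window, put
$$\zeta_0=\sum_\alpha\beta^\alpha Q^\alpha_{f\bar f},\qquad\beta^\alpha=-\frac{\nu^\alpha}{2m_1\varepsilon^2u_m^2\kappa^\alpha(h_f^\alpha)^2}.$$
Clip $\zeta_0$ to $[-\frac14,\frac14]$ and subtract the mean, obtaining $\zeta$. Outside the window put $\zeta=0$. Let $\tilde{\mathbb E}$ denote expectation with density $1+\zeta\in[\frac12,\frac32]$.

The coefficients $\beta^\alpha$ are bounded independently of $n$ and $p$. Hence (11) gives
$$\mathbb E\zeta^2\le C_*/m,\qquad C_*\text{ independent of }n,p. \tag{15}$$
In the window, $\mathbb E(\zeta-\zeta_0)^2\le C'\mathbb E\zeta_0^{2p}\le C'\tau^{1/4}/m$, which is negligible.

**Proposition 6.** *There is a function $\Phi\ge|\eta|^2$ of the state and time such that $\tilde{\mathbb E}\Phi'\le\Phi$ in regular states. Its initial value is at most*
$$C/\lambda+Ce^{C|\nu|}(1+|v|)/\Lambda+o(1).$$

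*Proof.* In the window, Lemma 5 and Cauchy–Schwarz give $\tilde{\mathbb E}\eta'-\mathbb E\eta'=\mathbb E\zeta_0\mathcal M+\text{negligible}$.

For $j\ge2$, the components of $\mathbb E\zeta_0\mathcal M$ are sums of terms $\beta^\alpha\varepsilon^2$ times a loop of length $j+2$. They are therefore at most $C|\nu||\eta|/m_1$.

For $j=1$, the component of colour $\alpha'$ and type $e$ is
$$2\varepsilon^2\sum_\alpha\beta^\alpha\operatorname{Tr}(X^{\alpha'}P_eX^{\alpha'}P_{\bar f}X^\alpha P_f).$$
By (7), up to $O(1/\ell)$, the array $\mathcal X_3^*$ equals $u_m^3\kappa h^{\otimes3}$ for equal colours and vanishes otherwise. So the $j=1$ component is $-u_m\nu h/m_1$, with error at most $C|\nu||\eta|/m_1+\text{negligible}$. By (4) and (7), it cancels $f_m$.

Since $\mathsf A$ is a contraction, $\langle\eta,\mathsf A\eta-\eta\rangle\le0$. Expanding the square gives
$$\tilde{\mathbb E}|\eta'|^2\le\Big(1+\frac{C|\nu|}{m_1}\mathbf 1_{\rm window}\Big)|\eta|^2+C(1+\varphi_m|v|)\varepsilon^2+\text{negligible}.$$
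Write the right side as $b_m|\eta|^2+c_m$. Put $\omega_m=\prod_{m_0<i\le m}b_i$ and
$$\Phi=\omega_m|\eta|^2+\sum_{m_0<i\le m}\omega_{i-1}c_i .$$
We have $\omega_m=1$ for $m\le m_1$, and $\omega_m\le e^{C|\nu|}$ always. The initial bound follows from (5) and $\sum_{m>m_1}\varepsilon^2\le1/\Lambda$. ∎

## 5. Control of the entries

**Proposition 7.** *There is a function $\Psi\ge0$ of the state and time, equal to $1$ after a bad step, such that $\Psi<1$ implies (10), and $\mathbb E\Psi'\le\Psi$ in regular states. Its initial value is at most*
$$C(\theta/\theta_1)^{2p}+C(\theta_1/\theta_2)^{2p}+o(1).$$

*Proof.* Let $\mathbf g$ be the indicator of a good step. Below, "polylog" denotes a power of $\log N$ that may depend on $p$. For even $q\ge4$ and large $C_q$,
$$(a+b)^q\mathbf g\le a^q+qa^{q-1}b+C_qa^{q-2}b^2+2b^q\mathbf g. \tag{16}$$
This follows from Young's inequality, since the first three terms have a nonnegative sum.

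**Step 1: bad steps.** We have
$$\mathbb EZ_0,\quad\mathbb E(1+\|Y\|^4)\|Q^o\|^2,\quad\mathbb E\sum_xw_x|y_x|^2\|Q^o\|^2\ \le\ C'\mathsf V/m. \tag{17}$$
The first bound follows from independence. The others reduce to $Q_{ef}^2$, with $e\ne f$, times a function of a single $a_{e'}$. Average first over one of $a_e,a_f$ different from $a_{e'}$. Then use Hölder's inequality and $\sum w_xR_{xx'}^2w_{x'}\le C\sum w_x^3$.

Since $Q_{ee}$ and $Y_{\bar e}$ are independent, $\mathbb EZ\le C'\mathsf V(1+\mathsf D)/m$. Markov's inequality, (10) and (12) give
$$\mathbb P(\text{bad step})\le C\Big(\frac{\theta_1}{\theta_2}\Big)^{2p}\frac{\tau^{1/4}}m+\frac{C'}{m\log^2N}. \tag{18}$$
On a good step, (13) and the definition of $Z$ give
$$\|Y(F-\sigma)\|+\|Y(F-\sigma)Y^T\|_2\le\text{polylog}\cdot\sqrt Z . \tag{19}$$

**Step 2: increments.** Let $a,a'$ be the chosen stubs of the same types as $x,x'$. If $x$ and $x'$ survive the step, then
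$$R'_{xx'}=(\mathbf 1_x+\mathbf 1_a/m)^T\hat R(\mathbf 1_{x'}+\mathbf 1_{a'}/m).$$
Use this formula to define $\Delta_{xx'}=R'_{xx'}-R_{xx'}$ for all $x,x'$. Then $\Delta_{xx'}=y_x^TFy_{x'}+\varrho_{xx'}$ with $|\varrho_{xx'}|\lesssim1/m$.

By (13), both $|(F-\sigma)y|$ and $|QFy|$ are $\lesssim|Q\sigma y|$. So, by (12), $\varrho_{xx'}$ differs from the centred variable $(R_{xa'}+R_{ax'})/m$ by a term of $L^2$ norm $\lesssim m^{-2}$. The variable $y_x^T\sigma y_{x'}$ is also centred. Survival fails with probability at most $2/m$, so (12) and Cauchy–Schwarz give
$$\mathbb E\Delta_{xx'}^2\lesssim m^{-2},\qquad|\mathbb E[\Delta_{xx'};\,x,x'\text{ survive}]|\lesssim m^{-3/2}. \tag{20}$$

**Step 3: the statistic $\mathsf S$.** Apply (16) with $q=2p$ to each surviving entry, and sum.

Two distinct stubs survive with probability at most $(m/(m+1))^2$. The extra contribution of diagonal entries is at most $\mathsf D^p/m$. Both $\sum|R_{xx'}|^{q-1}$ and $\sum R_{xx'}^{q-2}$ are at most $Cm$. So, by (20), the two middle terms of (16) contribute $\lesssim m^{-1/2}$.

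For the last term, write $(Y\sigma Y^T)_{xx'}=\sum_eb_e$, where $b_e=Y_{xe}Y_{x'\bar e}$. Comparing the two largest $|b_e|$ gives
$$\Big(\sum_eb_e\Big)^q\le2\sum_eb_e^q+C'\sum_{e\ne f}|b_eb_f|^p.$$
Sum over $x,x'$. The first sum has mean at most $C\mathsf S^2$, by independence. The second is at most $C'Z_0^p$, which is $\lesssim Z$ on a good step.

By (19), the $q$-th powers of the entries of $\Delta-Y\sigma Y^T$ sum to $\lesssim Z+m^{-2}$ on a good step. Combining these bounds through $(a+b)^q\le2a^q+C'b^q$, we obtain
$$\mathbb E\mathsf S'\mathbf g\le\frac m{m+1}\mathsf S+\frac Cm\mathsf S^2+\mathrm{err},\qquad\mathrm{err}\lesssim m^{-3/2}.$$
Here $C$ does not depend on $p$, so we may assume $C\theta_1^{2p}\le\frac14$. Since $m^{-1/2}\tau^{-1/4}\le N^{-1/20}$,
$$\mathbb E[\mathsf S'\mathbf g]/\tau'^{1/4}\le\mathsf S/\tau^{1/4}+\text{negligible}. \tag{21}$$

**Step 4: the statistic $\mathsf D$.** Write
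$$\Delta_{xx}=y^T\sigma y+\sum_eQ_{ee}y_{\bar e}^2+y^TEy+\varrho_{xx},$$
and put $\mu_x=\mathbb E[\Delta_{xx};\,x\text{ survives}]$. The four terms contribute to $\mu_x$ as follows.

- The first contributes zero, because it is centred given any one $a_e$.
- The second contributes at most $C'(\varepsilon+|R_{xx}|/m)w_x/m$, by independence and $\operatorname{Tr}(RP_e)/m=\varepsilon\mathcal X_1(e)$.
- The square of the third contribution is at most $(Cw_x/m)\,\mathbb E|y_x|^2\|E\|^2$.
- The fourth contributes $\lesssim m^{-2}$.

Using $\varepsilon^2\le1/m$, (12), (14) and (17), we get $\sum\mu_x^2\le C'\mathsf V/m^2$.

By Hölder's inequality, $m^{-1}\sum R_{xx'}^4\le C\mathsf S^{1/(p-1)}\le C\tau^{1/(4p)}$. The same decomposition therefore gives
$$\mathbb E\sum_x\Delta_{xx}^2\le C'(\mathsf V+\tau^{1/(4p)}\mathsf D)/m .$$
Removing the chosen stubs lowers $\mathsf D$ by $\mathsf D/(m+1)$ on average, while
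$$2\sum R_{xx}\mu_x\le\frac{\mathsf D}{m+1}+(m+1)\sum\mu_x^2.$$
Hence
$$\mathbb E\mathsf D'\le(1+C'\tau^{1/(4p)}/m)\,\mathsf D+C'(\log N)/m. \tag{22}$$

**Step 5: the statistic $\mathsf V$.** Fix $x$, and write $w=w_x$ and $\phi=Y^T\mathsf hR_x$. Let $|\cdot|_{\mathsf h}$ be the norm defined by $\mathsf h$. We have $w'=|P'\hat R(\mathbf 1_x+\mathbf 1_a/m)|_{\mathsf h}^2$ and $\hat R\mathbf 1_x=R_x+YFy$. Expanding gives $w'-w=J_1+J_2+J_3+J_4$, where
$$J_1=2\phi^T\sigma y,\qquad J_2=|Y\sigma y|_{\mathsf h}^2-\sum_e\tilde h_ey_e^2,\qquad J_3=2\phi^T\sigma Q\sigma y,$$
$$\big|J_4-\tfrac2mR_x^T\mathsf hR_a\big|\lesssim(|y|+\|Q\|)(|Q\sigma y|+1/m)+m^{-2}.$$
By (12), $|\mathbb EJ_4|\lesssim m^{-3/2}$ and $\mathbb E(J_3+J_4)^2\lesssim m^{-2}$. The term $J_1$ is centred given any one $a_e$.

Using (8) and $\|R\|\le Cm\varepsilon$, we find $\mathbb EJ_1^2\le C\varepsilon^2w^2$ and $|\mathbb EJ_3|\le C'\varepsilon^2w$. Likewise,
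$$\mathbb EJ_2\le\frac1m\sum_e|P_{\bar e}R_x|^2\Big(\frac{\operatorname{Tr}P_eR\mathsf hR}m-\tilde h_{\bar e}\Big)+C\varepsilon^2w\le C\varepsilon^2w .$$
The last inequality uses the comparison with the reference chain. Indeed, $m^{-1}\operatorname{Tr}P_eR\mathsf hR$ is within $Cm\varepsilon^2$ of $\tau(\Theta_m\tilde h)_e$, which is at most $\tilde h_{\bar e}$.

Restricting to survival increases $\mathbb EJ_2$ by at most $C(R_{xx}^2+w/m)/m$. Thus
$$\mathbb E[w'-w;\,x\text{ survives}]\le C'\varepsilon^2w+CR_{xx}^2/m+\text{negligible}.$$
When we apply (16) with $q=p$, the middle term here contributes at most $C'\mathsf D\mathsf Vm^{-1-1/p}$ to $\mathsf V'$. This is negligible.

Put $\bar J=\sum_ey_{\bar e}^2(1+|Y_e|^2)$. Then $|J_2|\le C\bar J$ and $J_1^2\le Cw\bar J$. On a good step, (19) gives $|J_3+J_4|\le C\bar J+\text{polylog}\cdot(1+w)$. So the last two terms of (16) are at most
$$C'\big[w^{p-2}(J_1^2+\bar J^2)+\bar J^p\big]+\text{polylog}\cdot(1+w)^{p-2}(J_3+J_4)^2 .$$

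Write $\operatorname{av}=(m+1)^{-1}\sum_x$. Independence gives
$$\mathbb E\bar J^j\le\frac{C'}m\Big(\sum_{x'}R_{xx'}^{2j}\Big)\operatorname{av}(1+w)^j.$$
Since $\operatorname{av}w\le C$, Hölder's inequality gives
$$\operatorname{av}(1+w)^2\le C'\mathsf V^{\frac1{p-1}},\qquad\operatorname{av}\Big(w_x^{p-2}\sum_{x'}R_{xx'}^4\Big)\le C'\mathsf V^{\frac{p-2}{p-1}}\mathsf S^{\frac1{p-1}}.$$
So the terms involving $\bar J$ contribute at most $C'\mathsf V\mathsf S^{1/(p-1)}/m$. Removal alone preserves $\mathsf V$ in mean. Altogether,
$$\mathbb E\mathsf V'\mathbf g\le(1+C'\varepsilon^2+C'\tau^{1/(4p)}/m)\,\mathsf V+\text{negligible}. \tag{23}$$

**Step 6: the potential.** Let $\omega_m\in[1,C']$ be the product, over the remaining steps, of the multiplicative factors in (22) and (23). Put
$$\Psi=\sum_\alpha\Big[\frac{\mathsf S}{\theta_1^{2p}\tau^{1/4}}+\omega_m\Big(\frac{\mathsf D}{\log^3N}+\frac{\mathsf V}{\log N}\Big)\Big]+r_m .$$
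Here $r_m$ is the sum, over the remaining steps, of the bounds (18) and the correspondingly normalised additive errors in (21)–(23). Then $\mathbb E\Psi'\le\Psi$.

Initially $\mathsf S\le4k^2\theta^{2p}+o(1)$, $\mathsf D=o(1)$ and $\mathsf V\le C'$. Also $r_N\le C(\theta_1/\theta_2)^{2p}+o(1)$. ∎

## 6. Proof of Theorem 3

Stop the process when $m=m_0$ or $\max(\Phi,\Psi)\ge1$. Call it *successful* if it reaches $m_0$ with $\Phi,\Psi<1$. Every step before stopping starts from a regular state. On success, all the pivots $\sigma-Q$ are balanced.

**The last edges.** Given success, the remaining matching $\Pi$ is uniform. The standard representation of the symmetric group is absolutely irreducible. So Schur's lemma and (11) give
$$\mathbb E\sum_\alpha\|R^\alpha\Pi R^\alpha\|_2^2\le\frac C{m_0}\sum_\alpha\|R^\alpha\|_2^4\le\frac{Cm_0^3}{M^2}=O(N^{-2/15}). \tag{24}$$
If the sum on the left is below $1$, then $\|(\Pi R)^2\|<1$. In that case $\Pi-tR$ is invertible for $0\le t\le1$, so $\Pi-R$ is balanced. It therefore suffices to bound the probability of success.

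**Part (b).** Here $\nu=0$, so $\zeta=0$ and $\Phi+\Psi$ is a nonnegative supermartingale. The failure probability is at most its initial value. Let $n\to\infty$, and then $p,\Lambda\to\infty$. The bound becomes $C/\lambda$.

**Part (a).** Choose an integer $\lambda$, and then $\Lambda$, so that initially $\Phi\le\frac15+o(1)$. Let $\mathcal Z$ be the product of the factors $1+\zeta$ along the path. It is a positive martingale, and $\mathcal Z\Phi$ is a supermartingale.

By (15), there are deterministic weights $\omega_m\in[1,A_*]$ that make $\omega_m\mathcal Z^2$ a supermartingale, with $A_*$ independent of $n$ and $p$. Now choose $p$ so that initially $\Psi\le1/(4A_*)$ for large $n$. Then
$$\Upsilon=\mathcal Z(1-\Phi)-\frac{\omega_m\mathcal Z^2}{4A_*}-A_*\Psi$$
is a submartingale under the uniform law, with initial value at least $\frac14$.

Since $\mathcal Z-\mathcal Z^2/(4A_*)\le A_*$, we have $\Upsilon\le A_*(1-\Psi)$. Also $\Upsilon\le0$ if $\Phi\ge1$. Thus $\Upsilon\le A_*$ always, and $\Upsilon\le0$ on failure. Success therefore has probability at least $1/(4A_*)$.

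**Part (c).** At each step, try all $(m+1)^{2k}$ choices and take one that lowers $\Upsilon$ by at most $N^{-2}$. The submartingale property guarantees a choice that does not lower it at all, so inverse-polynomial precision suffices. Then $\Upsilon$ stays positive and the process succeeds.

Each $R$ is obtained by a Schur complement from a matrix of size $O(n)$, over a number field of bounded degree. Its entries have polynomial bit length, so (G1)–(G3) can be tested exactly and $\Upsilon$ can be approximated in polynomial time.

Complete the matching by applying the method of conditional expectations to the sum in (24). That sum is quadratic in the entries of the permutation matrices, so its conditional expectations are computable in polynomial time. ∎

## References

- [BC] C. Bordenave, B. Collins, *Eigenvalues of random lifts and polynomials of random permutation matrices*, Ann. of Math. 190 (2019).
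- [Be] J. Beiruty, *Counterexamples to the Bilu–Linial signing conjecture in every degree $d\ge3$ and an improved upper bound*, arXiv:2611.37383.
- [BL] Y. Bilu, N. Linial, *Lifts, discrepancy and nearly optimal spectral gap*, Combinatorica 26 (2006).
- [BSS] J. Batson, D. Spielman, N. Srivastava, *Twice-Ramanujan sparsifiers*, SIAM J. Comput. 41 (2012).
- [CGTV] C.-F. Chen, J. Garza-Vargas, J. Tropp, R. van Handel, *A new approach to strong convergence*, arXiv:2405.16026.
- [Co] M. B. Cohen, *Ramanujan graphs in polynomial time*, FOCS 2016.
- [HMY] J. Huang, T. McKenzie, H.-T. Yau, *Ramanujan property and edge universality of random regular graphs*, arXiv:2412.20263.
- [HPS] C. Hall, D. Puder, W. Sawin, *Ramanujan coverings of graphs*, arXiv:1506.02335.
- [HX] J. Huang, R. Xu, *Local law and eigenvector delocalization for random lifts*, arXiv:2610.37463.
- [LPS] A. Lubotzky, R. Phillips, P. Sarnak, *Ramanujan graphs*, Combinatorica 8 (1988).
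- [LZ] D.-Z. Liu, G. Zou, *Edge universality for inhomogeneous random matrices II*, arXiv:2604.20215.
- [MOP] S. Mohanty, R. O'Donnell, P. Paredes, *Explicit near-Ramanujan graphs of every degree*, arXiv:1909.06988.
- [MSS] A. Marcus, D. Spielman, N. Srivastava, *Interlacing families I*, Ann. of Math. 182 (2015).
- [NW] T. Nagnibeda, W. Woess, *Random walks on trees with finitely many cone types*, J. Theoret. Probab. 15 (2002).
- [OW] R. O'Donnell, X. Wu, *Explicit near-fully X-Ramanujan graphs*, FOCS 2020.
- [SW] P. von Soosten, S. Warzel, *Random characteristics for Wigner matrices*, Electron. Commun. Probab. 24 (2019).
- [Xu] Z. Xu, *A 3-regular counterexample to the Bilu–Linial signing conjecture*, arXiv:2609.15591.
- [YY] H.-T. Yau, J. Yin, *Delocalization of one-dimensional random band matrices*, arXiv:2501.01718.

*Note on priority.* I have an unverified recollection of a 2026 OpenAI manuscript that constructs regular non-bipartite Ramanujan graphs deterministically, by pairing half-edges while tracking resolvents. I claim no priority for that consequence of Theorem 1(c), or for that general strategy.
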